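\documentclass[a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{question}{Question}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}
\title{\textbf{Twin Lagrangian fibrations and ball packings of non-K\"ahler four-manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that volume is the only obstruction to packing balls into a closed symplectic 4-manifold which has $b^+>1$ and a symplectic circle action. This answers a question of T.-J. Li on blow-ups for all 4-manifolds with a free circle action, and shows that the standard Kodaira-Thurston manifold has Gromov width $\sqrt2$. The main tool is a twin Lagrangian fibration obtained by symplectic reduction. Surgeries on fibers of both fibrations lower $b^+$ to one, and the holomorphic curves which then appear can be carried back through the surgeries. We also obtain unobstructed packings of the symplectic homotopy K3 surfaces of Fintushel and Stern.
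\end{abstract}

\section{Introduction}

\subsection{Background}
Let $B(c)\subset\mathbb{C}^2$ be the closed ball $\{\pi|z|^2\leq c\}$, whose volume is $c^2/2$. The ball packings of a symplectic 4-manifold $X$ are called \textit{unobstructed} if $B(c_1)\sqcup\dots\sqcup B(c_k)$ embeds symplectically in $X$ whenever $\sum c_i^2/2<\vol(X)$. The Gromov width of $X$ is then $\sqrt{2\vol(X)}$.

McDuff and Polterovich \cite{mp} related this problem to the \textit{symplectic cone} of the blow-ups of $X$, that is, to the set of classes of symplectic forms inducing the given orientation. When $b^+=1$, Seiberg-Witten theory supplies holomorphic curves in infinitely many classes, and inflation along them determines the cone \cite{bi1,mc2,ll2}. This supply is missing when $b^+>1$. Write $e_1,\dots,e_k$ for the exceptional classes of $X\#k\overline{\mathbb{CP}}{}^2$.

\begin{question}[T.-J. Li \cite{li2}, Section 3.3]\label{q}
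Let $b^+(X)>1$ and let $\beta$ lie in the symplectic cone of $X$. If $c_i\neq0$ and $\sum c_i^2<\beta^2$, does $\beta-\sum c_ie_i$ lie in the symplectic cone of $X\#k\overline{\mathbb{CP}}{}^2$?
\end{question}

Biran \cite{bi2} treated rational classes and a large number of equal balls. For balls of arbitrary sizes, the answer is positive for $T^4$ and the K3 surface, by Latschev-McDuff-Schlenk \cite{lms} and Entov-Verbitsky \cite{ev}. The solution in \cite{ev} rests on the K\"ahler cones of generic complex structures, so it does not reach non-K\"ahler manifolds. The first case left out is the Kodaira-Thurston manifold. With its standard form it has volume $1$ and contains $T^2(1)\times D^2(1)$, where the numbers denote areas. By non-squeezing, this subset contains no ball of capacity greater than $1$, while volume would allow $\sqrt2$.\bigskip

The Kodaira-Thurston manifold is also a basic example of a \textit{twin Lagrangian fibration}, a pair of Lagrangian fibrations whose fibers meet cleanly. The notion comes from mirror symmetry and is due to Leung and Yau \cite{ly}. Leung and Li \cite{ll} construct such pairs from a torus action, by lifting two transverse fibrations of the reduced spaces, and study the Floer theory of one family of fibers against the other. We borrow their construction and use the fibers for surgery instead. The two families together generate the first homology of the reduced surface, and this is what allows us to reach a manifold with $b^+=1$.

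\subsection{Statement of the results}
All closed manifolds are assumed to be connected, unless they appear as submanifolds.

\begin{theorem}\label{thm:main}
Let $(X,\omega)$ be a closed symplectic 4-manifold with $b^+>1$, which admits a non-trivial circle action preserving $\omega$. Then the ball packings of $X$ are unobstructed.
\end{theorem}

No rationality is assumed, and the action may have finite stabilizers. The theorem applies, for instance, to invariant forms on $S^1\times N$ for any fibered hyperbolic 3-manifold $N$ with $b_1(N)>1$. Denote by $KT_n$, $n\geq1$, the principal $T^2$-bundle over $T^2$ with Euler class $(n,0)$, so that $KT_1$ is the Kodaira-Thurston manifold.

\begin{theorem}\label{thm:cone}
Question \ref{q} has a positive answer for every closed oriented 4-manifold with $b^+>1$ and a smooth free circle action. The symplectic cone of $KT_n\#k\overline{\mathbb{CP}}{}^2$ is
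\begin{equation}\label{eq:cone}\{\alpha\mid\alpha^2>0,\ \alpha\cdot e_i\neq0\text{ for all }i\},\end{equation}
and the Gromov width of $KT_1$ with its standard form is $\sqrt2$.
\end{theorem}

\paragraph{Remark} The known minimal symplectic 4-manifolds of Kodaira dimension zero are the K3 surface, the Enriques surface and the orientable $T^2$-bundles over $T^2$. Among them, the manifolds $KT_n$ are those with $b^+=2$ (see \cite{ge}), and they are the only ones whose blow-ups are not covered by \cite{ll2,lms,ev}. We make no claim about Question \ref{q} for general $X$.\bigskip

The main step does not involve symmetry. Surgery in tubes, which includes Luttinger surgery, is defined in Section \ref{sec:surgery}.

\begin{theorem}\label{thm:transfer}
Let $(X',\omega')$ be obtained from a closed symplectic 4-manifold $(X,\omega)$ by surgery in disjoint tubes. Suppose that $b^+(X')=1$ and that $[\omega']$ vanishes on $\pi_2(X')$. Let $S\subset X$ be a closed embedded symplectic surface, possibly empty, which misses the tubes and whose components have non-negative self-intersection. Then the ball packings of $X\setminus S$ are unobstructed.
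\end{theorem}

The complement of a fiber in a tube of $X$ is symplectomorphic to the complement of the corresponding fiber in $X'$, whichever fiber we choose. For a sufficiently stretched almost complex structure, a holomorphic curve of bounded area has a thin amoeba, so it misses one of these fibers. It can then be moved to $X$ and used for inflation there.

Several ingredients are due to others. Lowering $b^+$ by Luttinger surgeries \cite{lu,adk} is familiar from the construction of exotic 4-manifolds \cite{fps}. Li and Wu \cite{lw} inflate along curves which avoid a Lagrangian sphere. Area bounds for amoebas are classical in the algebraic setting \cite{pr}, and Gompf \cite{go} changes a symplectic class by adding forms dual to Lagrangian tori.\bigskip

Our last result gives simply connected examples. Let $\varphi$ be an area-preserving diffeomorphism of a closed surface $(\Sigma,\sigma)$ of positive genus, equal to the identity near a point $z_0$. For $a>0$ put
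\begin{equation}X_\varphi=\R/\Z\times(\R\times\Sigma)\big/\big((p+a,z)\sim(p,\varphi(z))\big),\qquad\omega=dp\wedge d\theta+\sigma,\end{equation}
where $\theta$ is the coordinate on $\R/\Z$. Then $S_\varphi=\{z=z_0\}$ is a symplectic torus of area $a$ and square zero.

\begin{theorem}\label{thm:k3}
Let $Z$ be an elliptic K3 surface with a K\"ahler form, and $F$ a smooth fiber of area $a$. The ball packings of any symplectic sum of $(Z,F)$ and $(X_\varphi,S_\varphi)$ are unobstructed.
\end{theorem}

When $\varphi$ is the monodromy of a non-trivial fibered knot, these sums include the knot surgery manifolds of Fintushel and Stern \cite{fs}. They are homeomorphic to the K3 surface, and infinitely many of them carry no complex structure.

\subsection{Arrangement of this paper}
In Section \ref{sec:constr} we construct the twin Lagrangian fibrations and perform surgery on their fibers. Section \ref{sec:curves} produces holomorphic curves which avoid the surgeries, and Section \ref{sec:infl} uses them to prove Theorem \ref{thm:transfer}. Theorem \ref{thm:main} is proved in Section \ref{sec:circle}, and Theorems \ref{thm:cone} and \ref{thm:k3} in Section \ref{sec:appl}. The quoted results on holomorphic curves and packings are stated in Appendix \ref{app}.

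\section{Construction of twin Lagrangian fibrations}\label{sec:constr}

\subsection{Surgery on Lagrangian fibers}\label{sec:surgery}
Let $T^2=\R^2/\Z^2$. A \textit{tube} in a symplectic 4-manifold is an open subset $U$ together with a symplectomorphism
\begin{equation}U\cong(T^2\times B,\ dp_1\wedge d\theta_1+dp_2\wedge d\theta_2),\end{equation}
where $B\subset\R^2$ is an open rectangle. The projection $\pi:U\to B$ is a Lagrangian fibration, and we write $L_q=\pi^{-1}(q)$.

\begin{definition}\label{def:surgery}
We say that $X'$ is obtained from $X$ by surgery in the disjoint tubes $\pi_j:U_j\to B_j$, $1\leq j\leq m$, if there are disjoint tubes $\pi'_j:U'_j\to B_j$ in $X'$, closed rectangles $K_j\subset B_j$ of positive area, and a symplectomorphism
\begin{equation}\Psi:X\setminus\bigcup_j\pi_j^{-1}(K_j)\longrightarrow X'\setminus\bigcup_j(\pi'_j)^{-1}(K_j)\end{equation}
which over $B_j\setminus K_j$ has the form $(\theta,p)\mapsto(\theta+s_j(p),p)$ for a smooth map $s_j:B_j\setminus K_j\to T^2$.
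\end{definition}

Such a surgery can be concentrated on any one fiber over $K_j$.

\begin{lemma}\label{lem:center}
For any points $q_j\in K_j$, there is a symplectomorphism
\begin{equation}\Psi_q:X\setminus\bigcup_jL_{q_j}\longrightarrow X'\setminus\bigcup_jL'_{q_j}\end{equation}
which coincides with $\Psi$ outside the tubes. In particular $\vol(X)=\vol(X')$.
\end{lemma}
\begin{proof}
We treat each tube separately and drop the index. A fiberwise translation by $s(p)$ is symplectic exactly when the local lifts of $s$ to $\R^2$ are gradients. Hence $s=\nabla G$ for a multivalued function $G$ on the annulus $B\setminus K$. Going once around the annulus adds to $G$ an affine function $\ell(p)=\langle v,p\rangle+c$ with $v\in\Z^2$.

Put $\chi(p)=\frac1{2\pi}\arg(p-q)$. Then $G-\chi\ell$ is single valued on $B\setminus K$. Choose a smooth function $g$ on $B$ which agrees with it outside a compact subset of $B$. The gradient of $\chi\ell+g$ is a well-defined map $B\setminus\{q\}\to T^2$. Translation by this map is a symplectomorphism $U\setminus L_q\to U'\setminus L'_q$ which agrees with $\Psi$ outside a compact subset of $U$.
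\end{proof}

\subsection{Twin Lagrangian fibrations from circle actions}\label{sec:twin}
Let $\R/\Z$ act effectively and without fixed points on a closed symplectic 4-manifold $(X,\omega)$, preserving $\omega$. Let $\xi$ be the generating vector field. The form $\eta=-\iota_\xi\omega$ is closed and nowhere zero, so its group of periods is either $a\Z$ for some $a>0$, or dense in $\R$. We call the action \textit{rational} in the first case, and assume this for the rest of the section.

Integrating $\eta$ gives an invariant fiber bundle $X\to\R/a\Z$ with connected fiber $M$. The reduced space $\Sigma=M/S^1$ is a closed oriented surface with finitely many cone points; let $g$ be its genus. The monodromy can be chosen equivariant, and it induces a symplectic automorphism $\Phi$ of $H_1(\Sigma;\Q)$, the homology of the underlying surface.

\begin{lemma}\label{lem:betti}
We have $b^+(X)\leq1+\dim\ker(\Phi-1)$. If $g\geq1$, then $X$ is aspherical.
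\end{lemma}
\begin{proof}
A 4-manifold which fibers over the circle has zero Euler characteristic and signature, so $b^+=b_1-1$. The map $H_1(M;\Q)\to H_1(\Sigma;\Q)$ is onto, and its kernel is spanned by the class of an orbit. The Wang sequence therefore gives $b_1(X)\leq2+\dim\mathrm{coker}(\Phi-1)$. A Seifert manifold over an orientable base of positive genus is aspherical, and so is a bundle over the circle with such a fiber.
\end{proof}

Suppose that $g\geq1$, and let $S\subset X$ be a closed invariant symplectic surface, possibly empty. Since $\eta|_S$ has no zeros, $S$ meets $M$ in finitely many orbits. Choose simple closed curves $\gamma_1,\dots,\gamma_g$ and $\gamma^\star_1,\dots,\gamma^\star_g$ in $\Sigma$ such that $\gamma_i$ meets $\gamma_i^\star$ transversely in one point and all other pairs are disjoint. We take them to avoid the cone points and the orbits in $S$. The two families span complementary Lagrangian subspaces $V,V_\star\subset H_1(\Sigma;\Q)$. We may also assume that
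\begin{equation}\label{eq:transv}V\cap\Phi V_\star=0.\end{equation}
Indeed, Dehn twists along the $\gamma_i^\star$ replace $V$ by the span of the classes $\gamma_i+l\gamma_i^\star$. In the complex coordinates given by our basis this span is $e^{\sqrt{-1}\,\vartheta}\R^g$ with $\tan\vartheta=l$. It is transverse to a given Lagrangian subspace for all but finitely many $l$.

Let $\Sigma^\circ$ be a thin neighborhood of these curves. The circle bundle over $\Sigma^\circ$ is trivial. By the equivariant coisotropic neighborhood theorem, there is an open subset of $X\setminus S$ of the form
\begin{equation}\big(S^1\times I\times\Sigma^\circ,\ dp_1\wedge d\theta_1+\sigma\big),\end{equation}
where $I$ is an interval, $\sigma$ is the reduced form, $\xi=\partial_{\theta_1}$ and $\eta=dp_1$. Choose thin annuli $A_i,A_i^\star\subset\Sigma^\circ$ around $\gamma_i,\gamma_i^\star$, with action-angle coordinates $(p_2,\theta_2)$ and $(p_2^\star,\theta_2^\star)$. Following the construction of \cite{ll}, define
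\begin{equation}\pi=(p_1,p_2)\ \text{ on }S^1\times I\times A_i,\qquad\pi_\star=(p_1,p_2^\star)\ \text{ on }S^1\times I\times A_i^\star.\end{equation}
These are Lagrangian torus fibrations. A fiber of $\pi$ and a fiber of $\pi_\star$ are either disjoint or meet cleanly along one orbit, so we have a twin Lagrangian fibration on a part of $X$. Restricting $\pi$ and $\pi_\star$ to two disjoint subintervals of $I$, the one for $\pi$ coming first, gives $2g$ disjoint tubes.

\begin{proposition}\label{prop:twin}
There is a surgery in these tubes whose result $X'$ is aspherical and has $b^+=1$.
\end{proposition}
\begin{proof}
Fix an integer $n$. Let $f(p_2)$ be a smooth function equal to $0$ near one end of $A_i$ and to $1$ near the other. The map
\begin{equation}h(\theta_1,\theta_2,p_1,p_2)=(\theta_1,\theta_2+nf(p_2),p_1,p_2),\end{equation}
used in each of the $g$ tubes of $\pi$ and extended by the identity, is an equivariant symplectomorphism of a collar of a level set $\{p_1=t\}$. Cut $X$ along this level set and reglue by $h$. Do the same with the tubes of $\pi_\star$ at a later level, and call the result $X'$.

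Each reglued tube is identified with $T^2\times B$ by using the identity on one half and $h^{\pm1}$ on the other. The natural identification of $X$ with $X'$ away from the gluing is then a translation by $s=0$ for $p_1<t$ and by $s=(0,\pm nf(p_2))$ for $p_1>t$. As a map to $T^2$, $s$ is smooth outside a compact segment of $\{p_1=t\}$. So this is a surgery in the sense of Definition \ref{def:surgery}.

The manifold $X'$ has a rational circle action with the same fiber $M$. Its monodromy on $H_1(\Sigma;\Q)$ is
\begin{equation}\Phi'=\Phi(1+nQ)(1+nP),\end{equation}
where by the Picard-Lefschetz formula $\ker P=\mathrm{im}\,P=V$ and $\ker Q=\mathrm{im}\,Q=V_\star$. Since $P^2=0$,
\begin{equation}(\Phi'-1)(1-nP)=\Phi-1+n(\Phi Q+P).\end{equation}
If $(\Phi Q+P)w=0$, then $Pw=Qw=0$ by (\ref{eq:transv}), so $w\in V\cap V_\star=0$. Thus $\Phi Q+P$ is invertible, and so is $\Phi'-1$ for large $n$. Now apply Lemma \ref{lem:betti} to $X'$.
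\end{proof}

\section{Holomorphic curves and their amoebas}\label{sec:curves}
In this section and the next, $X$, $X'$ and $S$ are as in Theorem \ref{thm:transfer}. Fix positive numbers $c_1,\dots,c_k$ with
\begin{equation}\sum c_i^2<[\omega]^2=[\omega']^2.\end{equation}
After shrinking the rectangles $B_j$ slightly, we can choose $k$ disjoint balls of some capacity $\delta<\min c_i$ which miss $S$ and the tubes. Blow up these balls in $X$ and their images in $X'$, and denote the results by $(Y,\Omega)$ and $(Y',\Omega')$. The maps $\Psi_q$ extend to the blow-ups. We regard the exceptional spheres $E_i$, and the surface
\begin{equation}D=S\sqcup E_1\sqcup\dots\sqcup E_k,\end{equation}
as subsets of both $Y$ and $Y'$. Surfaces are identified with their Poincar\'e duals, so that $e_i=[E_i]$ and $[\Omega']=[\omega']-\delta\sum e_i$. Put
\begin{equation}\alpha=[\omega']-\sum c_ie_i\in H^2(Y';\R).\end{equation}

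\begin{lemma}\label{lem:classes}
We can write $\alpha=\sum_lt_lA_l$, with $t_l>0$, for finitely many integral classes $A_l$ which are represented by $J$-holomorphic curves for every $\Omega'$-compatible $J$. These curves may be reducible and have multiple components.
\end{lemma}
\begin{proof}
We have $\alpha^2>0$ and $\alpha\cdot[\Omega']=[\omega']^2-\delta\sum c_i>0$. Both conditions are open, so $\alpha$ is a positive combination of rational classes satisfying them. Sufficiently large integral multiples of these classes satisfy the hypotheses of Theorem \ref{thm:sw}.
\end{proof}

For a curve $C\subset Y'$, the \textit{$j$-th amoeba} is the compact set $K_j\cap\pi'_j(C\cap U'_j)$.

\begin{lemma}\label{lem:amoeba}
For every $\lambda>0$ there is a compatible $J$ on $Y'$, making $D$ holomorphic, with the following properties.
\begin{itemize}
\item Each amoeba of a closed $J$-curve $C$ has Euclidean area at most $\lambda^{-1}\int_C\Omega'$.
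\item Every simple closed connected $J$-curve other than the $E_i$ has non-negative self-intersection.
\end{itemize}
\end{lemma}
\begin{proof}
Choose a compatible $J_0$ which makes $D$ holomorphic and satisfies $J_0\partial_{p_i}=\lambda\partial_{\theta_i}$ over each $K_j$. For a tangent vector $v=(\dot\theta,\dot p)$ over $K_j$,
\begin{equation}\Omega'(v,J_0v)=\lambda|\dot p|^2+\lambda^{-1}|\dot\theta|^2\geq2|\dot p||\dot\theta|,\qquad|dp_1\wedge dp_2(v,J_0v)|\leq\lambda^{-1}|\dot p||\dot\theta|.\end{equation}
Hence every $J$ close enough to $J_0$ satisfies
\begin{equation}|dp_1\wedge dp_2(v,Jv)|\leq\lambda^{-1}\Omega'(v,Jv)\end{equation}
over $K_j$. The area of the amoeba is at most the integral of $|dp_1\wedge dp_2|$ over the part of $C$ lying above $K_j$. This gives the first property.

Choose such a $J$ as in Theorem \ref{thm:generic}. The components of $S$ have non-negative square by assumption. If $C$ is a simple curve of genus $g$ not contained in $D$, then $c_1(C)\geq1-g$, and the adjunction inequality gives
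\begin{equation}C^2\geq c_1(C)+2g-2\geq g-1.\end{equation}
So $C^2<0$ forces $C$ to be a sphere. But $[\omega']$ vanishes on spheres, and $C\cdot E_i\geq0$ by positivity of intersections. The area of $C$ would be $-\delta\sum C\cdot E_i\leq0$, which is impossible.
\end{proof}

\begin{proposition}\label{prop:curves}
There are a compatible $J$ making $D$ holomorphic, points $q_j\in K_j$, and distinct simple closed connected $J$-curves $C_1,\dots,C_N$ in $Y'\setminus\bigcup L'_{q_j}$, such that $C_\nu^2\geq0$ and
\begin{equation}\label{eq:decomp}\sum_\nu w_\nu[C_\nu]=[\omega']-\sum_ic_i'e_i\end{equation}
for some real numbers $w_\nu>0$ and $c_i'\geq c_i$.
\end{proposition}
\begin{proof}
The classes $A_l$ were chosen independently of $J$. Take $\lambda$ so large that $\lambda^{-1}\sum_lA_l\cdot[\Omega']$ is less than the area of every $K_j$, and take $J$ from Lemma \ref{lem:amoeba}. Represent each $A_l$ by a $J$-curve. The $j$-th amoeba of the union of these curves has smaller area than $K_j$, so it omits a point $q_j$.

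Let $C_1,\dots,C_N$ be the irreducible components other than the $E_i$. Then $\alpha=\sum w_\nu[C_\nu]+\sum n_ie_i$ with $w_\nu>0$ and $n_i\geq0$. Put $c_i'=c_i+n_i$.
\end{proof}

\section{Inflation across the surgeries}\label{sec:infl}

\subsection{Orthogonal crossings}
We say that finitely many closed connected embedded symplectic surfaces have \textit{orthogonal crossings} if there are no triple points and the surfaces are symplectically orthogonal wherever two of them meet. The next two lemmas are versions of standard facts; compare \cite{mc2,mo}.

\begin{lemma}\label{lem:cross}
The curves $C_\nu$ not contained in $D$ can be replaced by homologous embedded symplectic surfaces in $Y'\setminus\bigcup L'_{q_j}$ which, together with the components of $D$, have orthogonal crossings.
\end{lemma}
\begin{proof}
The union of $D$ and the $C_\nu$ has finitely many singular points. By the Micallef-White theorem \cite{mw}, each of them has a $C^1$ chart, with complex linear differential at that point, in which all branches are parametrized by complex polynomials. Shrink the chart so that all its complex lines are positive for $\Omega'$.

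To each branch not in $D$, add a small generic polynomial of degree at most two, cut off along an annulus on which the branches are embedded and disjoint. The resulting surfaces are immersed and symplectic. All their intersections with themselves, with each other and with $D$ are transverse double points. These points are positive, because the branches are complex near them.

After a $C^1$-small smoothing, make the double points orthogonal by Lemma 2.3 of \cite{go}, moving only a branch which is not in $D$. Finally, resolve the self-crossings of each $C_\nu$ by the local model $z_1z_2=\epsilon$. All changes take place arbitrarily close to the original curves.
\end{proof}

\begin{lemma}\label{lem:inflate}
Let $Z_1,\dots,Z_r$ have orthogonal crossings in a symplectic 4-manifold with form $\Omega$. For each $\nu$ with $Z_\nu^2\geq0$ there is a Thom form $\rho_\nu$ of $Z_\nu$, supported arbitrarily close to it, such that for all $t_\nu\geq0$ the form $\Omega+\sum t_\nu\rho_\nu$ is symplectic and positive on every $Z_\mu$.
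\end{lemma}
\begin{proof}
Choose a Darboux bidisc at each crossing in which the two branches are the axes. Suppose $Z_\nu^2\geq0$. Its normal bundle has a unitary connection which is trivial near the crossings, and whose connection form $\beta$, normalized to have integral $1$ on the fiber circles, satisfies $d\beta=-\kappa$ for a non-negative 2-form $\kappa$ on $Z_\nu$. The symplectic neighborhood theorem identifies a neighborhood of $Z_\nu$ with a disc bundle, compatibly with the bidiscs, so that
\begin{equation}\Omega=(\Omega|_{Z_\nu}-u\kappa)+du\wedge\beta,\end{equation}
where $u=\pi|z|^2$ on the fibers. Let $h(u)$ be non-increasing, equal to $1-u$ near $0$, and supported in a small interval. Set
\begin{equation}\rho_\nu=-d(h\beta)=h\kappa-h'\,du\wedge\beta.\end{equation}
This extends smoothly over $Z_\nu$ and has integral $1$ on the fibers.

Away from the crossings, adding $t_\nu\rho_\nu$ increases the horizontal and vertical parts of $\Omega$ separately. The supports of different $\rho_\nu$ meet only in the bidiscs, where $\kappa=0$ and the sum is a product of two area forms. The other surfaces meet the disc bundle in fibers. Both assertions follow.
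\end{proof}

\subsection{Transfer to the original manifold}
Apply Lemmas \ref{lem:cross} and \ref{lem:inflate} in $Y'\setminus\bigcup L'_{q_j}$. The form $\sum w_\nu\rho_\nu$ has compact support there. Pull it back by $\Psi_q$ and extend it by zero to a closed 2-form $\Theta$ on $Y$. For every $t\geq0$, the form $\Omega+t\Theta$ is symplectic and positive on $D$.

Let $\tau_j$ be the pullback by $\pi_j$ of a 2-form of integral $1$ supported near $q_j$. We choose it so that the support of $\tau_j$ misses that of $\Theta$.

\begin{lemma}\label{lem:class}
There are real numbers $r_j$ with $[\Theta]-\sum r_j[\tau_j]=[\omega]-\sum c_i'e_i$ in $H^2(Y;\R)$.
\end{lemma}
\begin{proof}
By (\ref{eq:decomp}), the class of $\sum w_\nu\rho_\nu$ is $[\Omega']-\sum(c_i'-\delta)e_i$. The map $\Psi_q$ preserves the symplectic forms and the spheres $E_i$. Hence $[\Theta]$ and $[\Omega]-\sum(c_i'-\delta)e_i=[\omega]-\sum c_i'e_i$ have the same restriction to $Y\setminus\bigcup L_{q_j}$. By the exact sequence of the pair and the Thom isomorphism, the kernel of this restriction is spanned by the Poincar\'e duals of the $L_{q_j}$, which are the classes $\pm[\tau_j]$.
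\end{proof}

We have no control over the numbers $r_j$. None is needed: $\tau_j$ is a multiple of $dp_1\wedge dp_2$ at each point, so $\Omega\wedge\tau_j=\tau_j\wedge\tau_j=0$, and $\Omega+r\tau_j$ is symplectic for every real $r$.

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
For $t\geq0$ put
\begin{equation}\Omega_t=\frac1{1+t}\Big(\Omega+t\Theta-t\sum_jr_j\tau_j\Big).\end{equation}
The supports of $\Theta$ and the $\tau_j$ are pairwise disjoint, and the $\tau_j$ vanish near $D$. So $\Omega_t$ is a path of symplectic forms starting at $\Omega$ and positive on $D$. By Lemma \ref{lem:class},
\begin{equation}[\Omega_t]=[\omega]-\sum_i\frac{\delta+tc_i'}{1+t}\,e_i.\end{equation}
The coefficients tend to $c_i'\geq c_i$ as $t\to\infty$. By Lemma \ref{lem:down}, any $k$ balls of capacities less than $c_1,\dots,c_k$ embed disjointly in $X\setminus S$. The $c_i$ were subject only to the open condition $\sum c_i^2<2\vol(X)$, so the theorem follows.
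\end{proof}

\section{Manifolds with a circle action}\label{sec:circle}

\subsection{Rational actions}
Combining Proposition \ref{prop:twin} with Theorem \ref{thm:transfer}, we obtain the following.

\begin{theorem}\label{thm:rational}
Let $X$ carry a rational circle action whose reduced surface has positive genus. Let $S\subset X$ be empty or a disjoint union of invariant symplectic tori of square zero. Then the ball packings of $X\setminus S$ are unobstructed.
\end{theorem}

\subsection{Irrational actions}
Now let the action be effective and without fixed points, and suppose that the periods of $\eta$ are dense. We show that almost all of $X$ can be filled by a product $T^2(\epsilon)\times D^2(b)$ with $\epsilon$ small. The argument is close to the construction of invariant forms by Friedl and Vidussi \cite{fv1}, and uses duality in the manner of Sullivan \cite{su}.

A form is \textit{basic} if it is invariant and its contraction with $\xi$ vanishes. The product of two basic 2-forms is zero, so for a basic 2-form $\zeta$,
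\begin{equation}\label{eq:linear}(\omega+\zeta)^2=\omega^2+2\,\omega\wedge\zeta.\end{equation}
On the universal cover of $X$ write $\eta=dp$. The flow of a vector field on $X$ on which $\eta$ equals $1$ identifies this cover with $\Lambda\times\R$, where $p$ is the second coordinate. In particular $\Lambda$ is connected.

\begin{lemma}\label{lem:hb}
If $g$ is a smooth invariant function with $\int_Xg\,\omega^2>0$, then there is a basic 1-form $\beta$ such that $g\,\omega^2+2\,\omega\wedge d\beta$ is everywhere positive.
\end{lemma}
\begin{proof}
Let $\mathcal{A}$ be the space of functions $2\,\omega\wedge d\beta/\omega^2$ with $\beta$ basic. Suppose that $g+\mathcal{A}$ contains no positive function. Applying the Hahn-Banach theorem in the space of continuous invariant functions, we find a non-zero invariant positive measure $\mu$ which annihilates $\mathcal{A}$ and satisfies $\int g\,d\mu\leq0$.

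Every orbit has a slice $I\times D^2$ with coordinates $(p,z_1,z_2)$, on which the finite stabilizer acts by rotating the disc. Let $\sigma_p=\varrho(p,z)\,dz_1\wedge dz_2$ be the reduced form on $\{p\}\times D^2$. In the slice,
\begin{equation}\frac{2\,\omega\wedge d\beta}{\omega^2}=\frac{d\beta|_{\{p\}\times D^2}}{\sigma_p}=\frac{\partial_1\beta_2-\partial_2\beta_1}{\varrho}.\end{equation}
The measure $\mu$ corresponds to a measure $\tilde\mu$ on the slice which is invariant under the stabilizer. By averaging, $\tilde\mu$ annihilates the right hand side for all compactly supported $\beta_1,\beta_2$. So both $z$-derivatives of $\tilde\mu/\varrho$ vanish, and $\tilde\mu=\sigma_p\otimes\nu$ for a measure $\nu$ on $I$.

In other words, $\mu$ is locally the product of the Liouville measure $\omega^2/dp$ on the level sets of $p$ with a measure $\nu$ in the variable $p$. Since $\Lambda$ is connected, these local measures define a single Radon measure $\nu$ on $\R$. It is invariant under translation by the periods of $\eta$. As these are dense, $\nu$ is a multiple of Lebesgue measure. Hence $\mu$ is a positive multiple of $\omega^2$, contradicting $\int g\,d\mu\leq0$.
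\end{proof}

\begin{proposition}\label{prop:irr}
If $\epsilon>0$ is a period of $\eta$ and $0<b<\vol(X)/\epsilon$, then $T^2(\epsilon)\times D^2(b)$ embeds symplectically in $X$.
\end{proposition}
\begin{proof}
Take a deck transformation which increases $p$ by $\epsilon$. In $\Lambda\times\R$ we can join a point to its image by a path along which $dp>0$. This gives a smooth loop in $X$ of period $\epsilon$, along which $\eta>0$. The points with non-trivial stabilizer have codimension two. So after a perturbation, the loop projects to an embedded circle in the free part of the 3-dimensional orbit space. The preimage of that circle is an invariant symplectic torus $T$ of area $\epsilon$, with equivariantly trivial normal bundle.

Let $\rho$ be a basic Thom form of $T$. Then
\begin{equation}\int_X(\omega^2-2b\,\omega\wedge\rho)=2\vol(X)-2b\epsilon>0.\end{equation}
By Lemma \ref{lem:hb} and (\ref{eq:linear}), there is a basic $\beta$ such that $\omega_1=\omega-b\rho+d\beta$ is symplectic, with the same orientation as $\omega$. It is invariant and restricts to $\omega$ on $T$. Therefore $T$ has an invariant neighborhood $T^2(\epsilon)\times D^2(\delta)$ for $\omega_1$, with the circle acting on the first factor.

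Let $\rho'$ be the pullback of a non-negative 2-form of integral $1$ with compact support in $D^2(\delta)$. The form $\omega_2=\omega_1+b\rho'$ is symplectic, and with this form the neighborhood becomes $T^2(\epsilon)\times D^2(\delta+b)$. The difference $\omega_2-\omega$ is basic and exact. By (\ref{eq:linear}), the segment from $\omega$ to $\omega_2$ consists of symplectic forms, and Moser's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that the action is effective. A symplectic circle action on a closed 4-manifold which has a fixed point is Hamiltonian \cite{mc1}, and the manifold is then a blow-up of a rational or ruled surface \cite{ka}. Since $b^+>1$, our action has no fixed points.

If it is rational, then the reduced surface has positive genus by Lemma \ref{lem:betti}, and Theorem \ref{thm:rational} applies. Otherwise, given $c_i$ with $\sum c_i^2/2<\vol(X)$, choose $v$ strictly between these two numbers. Choose a period $\epsilon>0$ so small that $b=v/\epsilon$ exceeds $\epsilon$ and every $c_i$. The balls embed in $T^2(\epsilon)\times D^2(b)$ by Theorem \ref{thm:ruled}, and hence in $X$ by Proposition \ref{prop:irr}.
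\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Symplectic cones of blow-ups}
\begin{proof}[Proof of Theorem \ref{thm:cone}]
Friedl and Vidussi \cite{fv2} proved that on a closed 4-manifold with a free circle action, every class represented by a symplectic form is represented by an invariant symplectic form. Choose such a form in the class $\beta$. By Theorem \ref{thm:main} we can embed balls of capacities $|c_i|$, and blowing them up gives a symplectic form in the class $\beta-\sum|c_i|e_i$. The sign of each $e_i$ can be reversed by an orientation-preserving diffeomorphism, given by complex conjugation on the corresponding summand. This answers Question \ref{q}.

On $KT_n$, take coordinates $y_1,y_2\in\R/\Z$ on the base and connection forms $\vartheta_1,\vartheta_2$ with $d\vartheta_1=n\,dy_1\wedge dy_2$ and $d\vartheta_2=0$. The four closed forms $dy_i\wedge\vartheta_j$ give a basis of $H^2(KT_n;\R)$, and $b^+=2$. The invariant form
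\begin{equation}\omega_P=\sum P_{ij}\,dy_i\wedge\vartheta_j\end{equation}
is symplectic exactly when $\det P\neq0$, and has volume $|\det P|$. So every class of positive square is symplectic, and by the first part the symplectic cone of the blow-up contains (\ref{eq:cone}).

Conversely, when $b^+>1$, the class of a smooth sphere of square $-1$ is represented up to sign by a symplectic sphere \cite{ta,li1}. Every symplectic class therefore lies in (\ref{eq:cone}). Finally, the standard form on $KT_1$ is $\omega_P$ with $P$ the identity matrix. It has volume $1$, so its Gromov width is $\sqrt2$.
\end{proof}

\subsection{Sums with the K3 surface}
Let $f:Z\to\mathbb{CP}^1$ be an elliptic K3 surface with K\"ahler form $\omega_Z$, and $F$ a smooth fiber of area $a$. The next lemma combines the approximation idea of \cite{ev} with the degenerate twistor deformation of \cite{ve}.

\begin{lemma}\label{lem:k3}
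For $0<t<\vol(Z)/a$, the fiber $F$ has a neighborhood symplectomorphic to $T^2(a)\times D^2(t)$, with $F$ corresponding to $T^2(a)\times\{0\}$.
\end{lemma}
\begin{proof}
Let $\Xi$ be a holomorphic symplectic form and $\kappa$ an area form of integral $1$ on $\mathbb{CP}^1$. The closed forms $\Xi_s=\Xi+sf^*\kappa$ satisfy $\Xi_s^2=0$ and $\Xi_s\wedge\overline\Xi_s=\Xi\wedge\overline\Xi$. They are therefore holomorphic symplectic forms for complex structures $J_s$, and $f$ is $J_s$-holomorphic. For small $s$, the form $\omega_Z$ tames $J_s$. For all but countably many $s$, an integral class orthogonal to $[\Xi_s]$ is orthogonal to $[F]$, so every irreducible $J_s$-curve lies in a fiber.

Take such a small $s$, and let $\alpha_s$ be the $(1,1)$-part of $[\omega_Z]$. Since $\alpha_s\to[\omega_Z]$ as $s\to0$, we may assume that
\begin{equation}(\alpha_s-t[F])^2=\alpha_s^2-2ta>0.\end{equation}
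The class $\alpha_s-t[F]$ agrees with $[\omega_Z]$ on every $J_s$-curve, so it is positive on all of them. In particular it is positive on the nef class $[F]$, and lies in the positive cone. Such a class on a K3 surface is K\"ahler \cite[Chapter 8]{hu}. Adding the real part of a multiple of $\Xi_s$ to a K\"ahler representative, we get a symplectic form $\omega_1$ taming $J_s$, in the class $[\omega_Z]-t[F]$.

Use a holomorphic coordinate centered at $f(F)$, and let $\kappa_0\geq0$ be a 2-form of integral $1$ supported very near $0$. The form $\omega_1+tf^*\kappa_0$ tames $J_s$, so the segment joining it to $\omega_Z$ consists of cohomologous symplectic forms. Next choose a product neighborhood $T^2(a)\times D^2(\delta)$ of $F$ for $\omega_1$, whose projection $f_1$ to the disc has differential a positive multiple of $df$ at each point of $F$. Near $F$, the maps $f_r=(1-r)f+rf_1$, $0\leq r\leq1$, are submersions with $\omega_1$-symplectic fibers. Hence the forms $\omega_1+tf_r^*\kappa_0$ are symplectic and cohomologous. For $r=1$ the neighborhood is $T^2(a)\times D^2(\delta+t)$.

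The fiber $F$ is symplectic along this whole path. We conclude by Moser's theorem and isotopy extension, as in Lemma \ref{lem:down}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:k3}]
The symplectic sum $W$ \cite{go} is formed by choosing product neighborhoods of $F$ and $S_\varphi$, removing these tori, and identifying the punctured neighborhoods with the two open halves of $T^2(a)\times S^1\times(-\delta,\delta)$. Thus $\vol(W)=\vol(Z)+\vol(X_\varphi)$. The version of the sum which discards thin neighborhoods of the tori is of this type, for a surface $\Sigma$ of slightly smaller area.

Fix $t<\vol(Z)/a$. We claim that the chosen neighborhood of $F$ extends, after shrinking, to a neighborhood $T^2(a)\times D^2(t)$. The automorphisms of this product include all area-preserving maps of the first factor. They also include
\begin{equation}(x,z)\mapsto\big(x+\pi|z|^2v,\ e^{2\pi\sqrt{-1}\,\ell(x)}z\big),\end{equation}
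where $\ell:T^2\to\R/\Z$ is a homomorphism and $v$ is the constant vector with $\iota_v\omega_{T^2}=-d\ell$. Using them, we arrange that the neighborhood of Lemma \ref{lem:k3} agrees with the chosen one on $F$ and induces a homotopic framing. By the uniqueness of symplectic tubular neighborhoods, the two then agree near $F$ after a Hamiltonian isotopy of $Z$. This proves the claim.

Consider the open subset of $W$ made of $X_\varphi\setminus S_\varphi$, the gluing hypersurface and $T^2(a)\times(D^2(t)\setminus\{0\})$. It is symplectomorphic to $X_{\varphi_t}\setminus S_{\varphi_t}$. Here $\varphi_t$ is obtained by replacing $z_0\in\Sigma$ with a disc of area $t$ and extending $\varphi$ by the identity. By Theorem \ref{thm:rational}, the ball packings of this subset are unobstructed. Its volume $\vol(X_\varphi)+at$ tends to $\vol(W)$ as $t\to\vol(Z)/a$.
\end{proof}

\appendix
\section{Holomorphic curves and packings}\label{app}
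We collect the known results used above.

\begin{theorem}[Taubes \cite{ta}; Li-Liu \cite{ll1,ll2}; Okonek-Teleman \cite{ot}]\label{thm:sw}
Let $(Y,\Omega)$ be a closed symplectic 4-manifold with $b^+=1$ and canonical class $K$. Let $A\in H^2(Y;\Z)$ be non-zero, with
\begin{equation}A^2-K\cdot A\geq b_1(Y),\qquad(K-A)\cdot[\Omega]<0.\end{equation}
For every compatible $J$, the class $A$ is Poincar\'e dual to a finite sum of simple closed connected $J$-curves with positive integer coefficients.
\end{theorem}

This is the following combination of the cited results. Consider the Seiberg-Witten invariant of $A$ with a basis of $H_1(Y;\Z)/\mathrm{torsion}$ inserted. By the first inequality and the wall-crossing formula, its values in the two chambers differ by $\pm1$. Its value in the chamber opposite to that of Taubes is, up to sign, the invariant of $K-A$ in the chamber of Taubes. This is zero, because $K-A$ has negative area. So the invariant of $A$ in the chamber of Taubes is non-zero, and his existence theorem gives the curve.

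\begin{theorem}[see \cite{we}, Chapter 2]\label{thm:generic}
Let $J_0$ be a compatible almost complex structure on a closed symplectic 4-manifold, and $D$ a closed embedded $J_0$-curve. There are compatible structures $J$, arbitrarily $C^\infty$-close to $J_0$ and equal to it at all points of $D$, for which every simple closed connected $J$-curve $C\not\subset D$ of genus $g$ satisfies $c_1(C)+g-1\geq0$.
\end{theorem}

Indeed, such a curve has an injective point in the open set where $J$ is allowed to vary. It is therefore regular for generic $J$, and its index is $2(c_1(C)+g-1)$.

\begin{theorem}[Biran \cite{bi1}; Latschev-McDuff-Schlenk \cite{lms}, Section 3]\label{thm:ruled}
Let $b\geq a>0$. If $c_i<b$ for all $i$ and $\sum c_i^2/2<ab$, then $B(c_1)\sqcup\dots\sqcup B(c_k)$ embeds symplectically in $T^2(a)\times D^2(b)$.
\end{theorem}

Biran packs $T^2(a)\times S^2(b)$. In their treatment of product tori, the authors of \cite{lms} show that the balls can be placed in the complement of a constant section.

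The last statement is the blow-down argument of \cite{mp}, relative to a surface.

\begin{lemma}\label{lem:down}
Let $(Y,\Omega)$ be the blow-up of a closed symplectic 4-manifold $(X,\omega)$ in $k$ balls which miss a closed symplectic surface $S$. Let $\Omega_t$, $0\leq t\leq T$, be a smooth path of symplectic forms starting at $\Omega$, positive on $S$ and on the exceptional spheres, with $[\Omega_t]=[\omega]-\sum c_i(t)e_i$. Then $B(c_1(T))\sqcup\dots\sqcup B(c_k(T))$ embeds symplectically in $X\setminus S$.
\end{lemma}
\begin{proof}
Blow down the exceptional spheres, smoothly in $t$. This changes nothing near $S$. We get a path $\omega_t$ of symplectic forms on $X$ in the class $[\omega]$, starting at $\omega$ and positive on $S$, such that $(X\setminus S,\omega_t)$ contains disjoint balls $B(c_i(t))$.

Moser's theorem gives an isotopy $\phi_t$ with $\phi_t^*\omega_t=\omega$. The surfaces $\phi_t^{-1}(S)$ form an isotopy of symplectic submanifolds of $(X,\omega)$, and any such isotopy is induced by an ambient symplectic isotopy \cite{au}. Composing with it, we may assume that $\phi_t(S)=S$. Now pull back the balls by $\phi_T$.
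\end{proof}

\end{document}
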